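\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{{\rm d}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} (\emph{#2}).}

\begin{document}

\title[The affine base of a Lagrangian fibration]{The affine base of a
Lagrangian fibration\\ is a symplectic invariant}
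\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{Lagrangian fibration} $\pi\colon M\to B$ with compact connected
fibers gives its base an integral affine structure. We prove that this
structure depends only on the symplectic manifold $M$ and on the homotopy
class of a fiber, provided that $\pi$ has a Lagrangian section over the
universal cover of $B$. The base need not be compact, complete or convex,
and its developing map need not be injective. If $M=\T^n\times V$ with
$V\subset\R^n$ open and connected, no condition on the homotopy class is
needed: every Lagrangian fibration of $M$ has base $V$. In particular,
$\T^n\times U$ and $\T^n\times V$ are symplectomorphic if and only if $U$
and $V$ differ by an integral affine map. This was known, by work of
Sikorav and Eliashberg, for sets with vanishing first cohomology. The proof
attaches to each fiber of one fibration a probability measure on the base
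of the other, and uses the local homotheties of the affine structure to
show that this measure is a point mass.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ denotes a connected symplectic manifold of
dimension $2n$, without boundary and possibly open. We write
$\T^n:=\R^n/\Z^n$, and we define Hamiltonian vector fields by
$\omega(\mathcal X_H,\cdot)=-\dd H$.

\subsection{Definitions}

\begin{definition}
A \emph{Lagrangian fibration} is a proper surjective submersion
$\pi\colon M\to B$ whose fibers are connected and Lagrangian.
\end{definition}

The fibers are tori, and the action variables form an atlas of $B$ with
transition maps in $\GL(n,\Z)\ltimes\R^n$; see Section~\ref{sec:aa}. We
call $B$, with this integral affine structure, the \emph{affine base} of
$\pi$. The following fibrations are our models.

\begin{definition}
A \emph{spread domain} is a connected $n$-manifold $B$ together with a
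local diffeomorphism $p=(p_1,\dots,p_n)\colon B\to\R^n$. We associate to it
the symplectic manifold
\[
X(B):=\T^n\times B,\qquad \omega=\sum_i\dd p_i\wedge\dd\theta_i,
\]
and its projection to $B$, with fibers $T_b:=\T^n\times\{b\}$.
\end{definition}

Connected open subsets of $\R^n$ are spread domains. So is the universal
cover of any connected integral affine manifold, with $p$ the developing
map.

\begin{definition}
A Lagrangian fibration $\pi\colon M\to B$ is \emph{split} if its pullback
to the universal cover $\widetilde B$ has a Lagrangian section, that is, if
this pullback is isomorphic to $X(\widetilde B)$.
\end{definition}

\begin{remark}
A fibration is split if it has a Lagrangian section. It is also split if
$\pi_2(B)=0$, because the obstructions found by Duistermaat \cite{Du80} lie
in the second cohomology of $\widetilde B$.
\end{remark}

\subsection{The rigidity problem}
By construction, the affine base is an invariant of the pair $(M,\pi)$. We
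ask whether it can be recovered once $\pi$ is forgotten. In mechanical
terms: do two nonsingular integrable systems on the same phase space have
the same range of action variables? In the language of mirror symmetry: does
a symplectic manifold determine the base of its torus fibration? Some
restriction is necessary, since a $4$-torus can be fibered in homotopically
different ways over nonisomorphic bases (Example~\ref{ex:torus}).

\subsection{Open subsets of $\R^n$: Benci, Sikorav and Eliashberg}
The classical case of the problem concerns the manifolds
$\T^n\times U\subset{\rm T}^*\T^n$, where $U\subset\R^n$ is open and
connected. Following Benci, Sikorav \cite{Si89} showed that a
symplectomorphism $\T^n\times U\to\T^n\times V$ forces $V=AU+c$, with
$A\in\GL(n,\Z)$ and $c\in\R^n$, when the first cohomology groups of $U$ and
$V$ vanish. Eliashberg \cite{El91} built his shape invariants on this
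argument.

The argument rests on Gromov's theorem \cite{Gr85} that a closed exact
Lagrangian in a cotangent bundle meets the zero section. This gives an
inclusion $AU+c\subset V$, and the inverse symplectomorphism gives an
inclusion the other way. The cohomological hypothesis guarantees that the
two affine maps are inverse to each other. The ambient cotangent bundle is
used as well, and it is not available when the developing map fails to be
injective.

\subsection{Goal of this article}
We solve the rigidity problem for all split fibrations
(Theorem~\ref{A}). As a special case we remove the hypothesis from the
theorem of Sikorav and Eliashberg (Theorem~\ref{D}). To our knowledge
neither statement was known. For closed manifolds with $\pi_2(B)=0$, the
family Floer theory of Abouzaid \cite{Ab17} relates Lagrangians in $M$ to
sheaves on a mirror space built from $B$; we do not use it.

There are two difficulties. First, $X(B)$ is in general neither convex at
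infinity nor geometrically bounded; it may well have finite volume. We
observe that holomorphic \emph{discs} can nevertheless be kept from
escaping, which is all that Lagrangian Floer theory requires. Second, we
have no way to straighten the fibers of an unknown fibration. Instead we
test them against the symplectic homogenization of Viterbo \cite{Vi23}, in
the form given by Monzner, Vichery and Zapolsky \cite{MVZ12}, which we
extend to $X(B)$. The idea of applying such a functional to the functions on
the base of a fibration is due to Entov and Polterovich \cite{EP06}. What
singles out one fiber is the covariance of the functional under the locally
defined translations and homotheties of the affine structure.

\section{Floer theory over a spread domain}\label{sec:floer}

Apart from Lemma~\ref{lem:confine}, this section collects standard facts in
the form in which we use them.

\subsection{Confining almost complex structures}

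\begin{definition}
An $\omega$-compatible almost complex structure $J_0$ on $M$ is
\emph{confining} if, for every compact $K\subset M$ and every $E>0$, some
compact subset of $M$ contains the images of all smooth maps $v$ from the
open disc to $M$ with the following properties: $v$ sends the complement of
a compact set into $K$, and the restriction of $v$ to $v^{-1}(M\setminus K)$
is $J_0$-holomorphic and has area at most $E$.
\end{definition}

\begin{lemma}\label{lem:confine}
The total space of any Lagrangian fibration carries a confining structure
$J_0$ which is invariant under translations of the angle variables. The
pullback of $J_0$ to any covering space is confining.
\end{lemma}

The proof is given in Section~\ref{sec:confine}.

\subsection{Filtered Floer homology}
Let $B$ be a spread domain and $M=X(B)$. Fix a $\T^n$-invariant confining
structure $J_0$ and a point $b\in B$, and put
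\[
T:=T_b,\qquad \lambda_b:=\sum_i\big(p_i-p_i(b)\big)\,\dd\theta_i .
\]
We consider closed Lagrangians on which $\lambda_b$ is exact, each with a
chosen primitive. On $T$ the primitive is $0$. Floer homology has
coefficients in $\Z/2$ and is ungraded. All almost complex structures equal
$J_0$ outside a compact set, and all Hamiltonian terms have compact support.

The facts below are proved in
\cite{Oh97,Se08,MVZ12,LZ18,KS21} for closed or convex symplectic manifolds.
Their proofs count maps from discs with boundary punctures, with boundary on
closed Lagrangians which may move along the boundary. The geometry at
infinity enters only through a $C^0$ bound for such maps when their energy
is bounded. Here that bound is the confining property, and exactness
excludes bubbling, so the proofs apply unchanged. They also apply on the
finite covers $(\R^n/\Lambda)\times B$, $\Lambda\subset\Z^n$.

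\begin{enumerate}[{\rm (F.1)}]
\item\label{F1} There is a persistence module $\HF^c(L,L')$, $c\in\R$, with
direct limit $\HF(L,L')$. If $L$ and $L'$ are transverse, it is the homology
of the subcomplex of $\CF(L,L';J)$ spanned by the intersection points of
action $<c$. Any regular $\omega$-tame family $J$ may be used, and there are
regular families arbitrarily close to $J_0$.
\item\label{F2} There are associative products
$\HF^c(L,L')\otimes\HF^{c'}(L',L'')\to\HF^{c+c'}(L,L'')$. For $c>0$,
$\HF^c(L,L)=\HF(L,L)$ is the ring $H_*(L)$ with the intersection product,
and its unit acts by the persistence maps.
\item\label{F3} Let $(L_a)_{a\in[0,1]}$ be an isotopy generated by a
Hamiltonian whose absolute value on the $L_a$ is less than $R$. Moving
boundary conditions define an element $x\in\HF^R(L_0,L_1)$, invertible in
the direct limit. The continuation map $\HF^c(L,L_0)\to\HF^{c+R}(L,L_1)$ is
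multiplication by $x$.
\end{enumerate}

\subsection{Spectral invariants}
Let $\varphi$ belong to the group $\Ham(M)$ of compactly supported
Hamiltonian diffeomorphisms. Since $M$ is connected and not compact,
$\varphi^*\lambda_b-\lambda_b$ has a unique primitive with compact support.
This determines a primitive on $\varphi(T)$. By (F.\ref{F3}),
$\HF(T,\varphi(T))\cong H_*(T)$. By (F.\ref{F2}), the image of
$\HF^c(T,\varphi(T))$ in $H_*(T)$ is an ideal $I^c$. Set
\[
\ell_+(\varphi):=\inf\{c\mid I^c=H_*(T)\},\qquad
\ell_-(\varphi):=\inf\{c\mid I^c\neq0\}.
\]
Note that a nonzero ideal contains the class of a point, and that a class
with nonzero top degree component generates the whole ring. Let
$\varphi_H^t$ be the flow of $H\in C_c^\infty(M)$.

\begin{enumerate}[{\rm (S.1)}]
\item\label{S1} $\ell_+(\varphi_H^t)$ is the action
$\int_0^tH(x(\sigma))\,\dd\sigma-\int x^*\lambda_b$ of an orbit
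$x\colon[0,t]\to M$ of $H$ with endpoints on $T$. The set of these actions
is closed and nowhere dense.
\item\label{S2} $\ell_+$ is monotone and $1$-Lipschitz as a function of the
(time dependent) generating Hamiltonian, for the uniform norm. Moreover
$t\min_TH\le\ell_+(\varphi_H^t)\le t\max_TH$ for $t\ge0$.
\item\label{S3} $\ell_+(\varphi\psi)\le\ell_+(\varphi)+\ell_+(\psi)$ and
$\ell_-(\varphi)=-\ell_+(\varphi^{-1})$.
\end{enumerate}

\begin{definition}
The \emph{homogenization} of $H\in C_c^\infty(M)$ at $b$ is
\[
\zeta_b(H):=\lim_{t\to+\infty}\frac{\ell_+(\varphi_H^t)}{t}.
\]
The limit exists by (S.\ref{S2}) and (S.\ref{S3}).
\end{definition}

\section{Summary result: Theorem~\ref{A}}

The following statement answers the question of the introduction. It is
deduced in Section~\ref{sec:AD} from the more precise results of the next
section.

\begin{theoremL}\label{A}
Let $\pi\colon M\to B$ be a split Lagrangian fibration, and let
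$\pi'\colon M\to B'$ be any Lagrangian fibration of the same symplectic
manifold. Assume one of the following:
\begin{enumerate}[{\rm (H.i)}]
\item\label{Hi} $\pi$ sends the loops in a fiber of $\pi'$ to contractible
loops in $B$;
\item\label{Hii} $B$ is an open subset of $\R^n$, and $\pi$ is the
projection $X(B)\to B$.
\end{enumerate}
Then there is an isomorphism of integral affine manifolds
$\Psi\colon B\to B'$ such that $\pi'^{-1}(\Psi(b))$ meets $\pi^{-1}(b)$ for
every $b\in B$.
\end{theoremL}

Condition (H.\ref{Hi}) holds if the fibers of the two fibrations are
homotopic, and it is automatic if $B$ is simply connected. The manifold $M$
may be closed or open, and $\pi'$ is not assumed to be split.

\section{Main results: Theorems~\ref{B}, \ref{C}, \ref{D}}

Let $B$ be a spread domain. Given $b\in B$, we call \emph{elementary} the
vector fields
\begin{equation}\label{eq:elem}
Y=\sum_is_i\,\partial_{p_i}\quad(s\in\R^n,\ |s|=1)
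\qquad\text{and}\qquad
Y=\sum_i\big(p_i-p_i(b)\big)\,\partial_{p_i}.
\end{equation}
They are defined both on $B$ and on $X(B)$. Their flows $Y_t$ are usually
incomplete. If $H$ has compact support and $t$ is small, we extend
$H\circ Y_{-t}$ by zero.

\begin{theoremL}\label{B}
The functionals $\zeta_b\colon C_c^\infty(X(B))\to\R$ have the following
properties.
\begin{enumerate}[{\rm (P.i)}]
\item\label{Pi} $\zeta_b$ is monotone, invariant under $\Ham(X(B))$, and
satisfies $\min_{T_b}H\le\zeta_b(H)\le\max_{T_b}H$.
\item\label{Pii} $\zeta_b$ is linear on every Poisson commutative subspace.
\item\label{Piii} For each compact $K\subset B$ there is $\epsilon>0$ such
that
\[
\zeta_{Y_t(b)}(H\circ Y_{-t})=\zeta_b(H)
\]
whenever $b\in K$, $\supp H\subset\T^n\times K$, $|t|<\epsilon$, and $Y$ is
one of the fields \eqref{eq:elem}.
\end{enumerate}
\end{theoremL}

\begin{theoremL}\label{C}
Let $\pi'\colon X(B)\to B'$ be a Lagrangian fibration, with fibers $L_u$,
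$u\in B'$. There is a unique map $\Psi\colon B\to B'$ such that
\[
\zeta_b(h\circ\pi')=h(\Psi(b))\qquad\text{for all }h\in C_c^\infty(B'),\
b\in B.
\]
Moreover:
\begin{enumerate}[{\rm (P.1)}]
\item\label{P1} no element of $\Ham(X(B))$ displaces $L_{\Psi(b)}$ from
$T_b$;
\item\label{P2} the projection $\theta\colon L_u\to\T^n$ induces an
isomorphism on $H_1(\,\cdot\,;\Z)$, and $\lambda_b$ is exact on
$L_{\Psi(b)}$;
\item\label{P3} $\Psi$ is a finite covering and a local isomorphism of
integral affine manifolds;
\item\label{P4} $\Psi$ is bijective if $p$ is injective or if $B$ is simply
connected.
\end{enumerate}
\end{theoremL}

These results classify the manifolds $X(B)$ in the two cases of
(P.\ref{P4}).

\begin{theoremL}\label{D}
\leavevmode
\begin{enumerate}[{\rm (E.1)}]
\item\label{E1} Let $U,V\subset\R^n$ be arbitrary connected open sets. Then
$\T^n\times U$ and $\T^n\times V$ are symplectomorphic if and only if
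$V=AU+c$ for some $A\in\GL(n,\Z)$ and $c\in\R^n$.
\item\label{E2} Let $B_1$ be a simply connected spread domain and $B_2$ any
spread domain. Then $X(B_1)$ and $X(B_2)$ are symplectomorphic if and only
if $B_1$ and $B_2$ are isomorphic integral affine manifolds.
\item\label{E3} If $B$ is a simply connected spread domain or a connected
open subset of $\R^n$, then every Lagrangian fibration of $X(B)$ is the
image of the standard one by a symplectomorphism.
\end{enumerate}
\end{theoremL}

For instance, by (E.\ref{E3}), every Lagrangian fibration of ${\rm T}^*\T^n$
has global action-angle variables, and its actions range over all of $\R^n$.
The fibers are not assumed to be graphs.

\section{Proof of Theorem~\ref{B}}

The main point is the following estimate, from which (P.\ref{Pii}) follows.
Fix $b\in B$, a compact set $K\ni b$, and $R>\max_K|p-p(b)|$. Then
\begin{equation}\label{eq:bound}
\ell_+(\varphi)+\ell_+(\varphi^{-1})\le4nR
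\qquad\text{if }\varphi^{\pm1}(T)\subset\T^n\times K .
\end{equation}
For $B=\R^n$, a bound of this kind was conjectured by Viterbo and proved by
Shelukhin \cite{Sh22}; see also \cite{GV22,Vi22}. We need it for an
arbitrary spread domain, and we prove it in Steps 1 and 2 by means of double
covers. As in \cite{KS21,Sh22}, the mechanism is an operation on Floer
homology whose effect on the action is controlled by $K$ alone.

By (S.\ref{S2}) we may perturb $\varphi$, enlarging $K$ slightly, so that
$L:=\varphi(T)$ is transverse to $T$. For $0\le k\le n$ let
\[
M_k:=\big(\R^n/(\Z^k\times(2\Z)^{n-k})\big)\times B .
\]
Thus $M_n=M$, and each $q\colon M_{k-1}\to M_k$ is a double cover. Let
$T^{(k)}$ and $L^{(k)}$ be the preimages of $T$ and $L$ in $M_k$. The lift
of $\varphi$ takes the first to the second. Write $\HF_k^c$ for
$\HF^c(T^{(k)},L^{(k)})$, computed with a regular family $J$ lifted from
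$M$.

\step{1}{The deck transformation is trivial after a bounded shift}
Let $\tau$ be the deck transformation of $M_{k-1}\to M_k$. It acts on the
complex $\CF(T^{(k-1)},L^{(k-1)};J)$, preserving the action. We claim that
\begin{equation}\label{eq:tau}
\tau_*z=z\ \text{ in }\HF_{k-1}^{c+2R},\qquad\text{for every }
z\in\HF^c_{k-1}.
\end{equation}
In this step we omit the superscript $(k-1)$.

The map $\tau$ is the time one map of the flow $\tau_a$ of $p_k-p_k(b)$.
This flow preserves $\lambda_b$, $J_0$ and $T$. Its Hamiltonian vanishes on
$T$ and is less than $R$ in absolute value on each $\tau_aL$. Let $a(s)$ be
a monotone function equal to $0$ at the input end of the strip and to $1$ at
the output end. For $r\in[0,1]$, consider holomorphic strips with one
boundary component on $T$ and the other on the moving Lagrangian
$\tau_{ra(s)}L$. Use the family $J$ at the input end and $(\tau_r)_*J$ at
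the output end; both equal $J_0$ outside a compact set. For every $r$, the
map $\tau_r$ identifies the output complex with $\CF(T,L;J)$.

For $r=0$ the count of these strips is the identity. For $r=1$ it is
$\tau_*^{-1}\circ\Theta$, where $\Theta$ is the continuation map of the
isotopy $(\tau_aL)$. The parametrized moduli space therefore gives a chain
homotopy between $\Theta$ and $\tau_*$. By the energy identity for moving
boundary conditions, it raises the action by at most $R$. Together with
(F.\ref{F3}) this yields
\[
\tau_*z=z\cdot x\ \text{ in }\HF^{c+2R}(T,L),\qquad\text{where }
x\in\HF^R(L,L)=H_*(L).
\]

It remains to see that $x$ is the unit. The isomorphism
$\HF(T,L)\cong H_*(T)$ can be defined with data lifted from $M_k$, so it
commutes with $\tau_*$. As $\tau$ is a translation of $T$, it follows that
$\tau_*$ is the identity of $\HF(T,L)$. By (F.\ref{F3}), $\HF(T,L)$ is a
free module of rank one over $H_*(L)$. Hence $x=1$, and \eqref{eq:tau}
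follows from (F.\ref{F2}).

\step{2}{Proof of \eqref{eq:bound}}
Strips lift uniquely to covers. So the Floer complex in $M_{k-1}$ is a free
module over the group ring of $\{1,\tau\}$, and its quotient by the image of
$1+\tau$ is the Floer complex in $M_k$. For each $c$ we obtain an exact
sequence
\[
\HF_k^c\xrightarrow{\ q^!\ }\HF^c_{k-1}\xrightarrow{\ q_*\ }\HF_k^c
\xrightarrow{\ \delta\ }\HF_k^c\xrightarrow{\ q^!\ }\HF^c_{k-1},
\qquad q^!q_*=1+\tau_* .
\]
In the direct limit this is the transfer sequence of the double cover
$T^{(k-1)}\to T^{(k)}$. There $\delta$ is the cap product with $e_k$, where
$e_j\in H^1(T^{(k)};\Z/2)$ denotes the class of $\dd\theta_j$ for $j\le k$.

Let $\ell^0_\pm$ be the spectral invariants of the lifted diffeomorphisms in
$M_0$, and let $c>\ell_-^0(\varphi)$. We construct classes
$z_k\in\HF_k^{c+2kR}$ whose images in $H_*(T^{(k)})$ satisfy
\[
\langle e_1\cdots e_k,\,z_k\rangle=1 .
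\]
Take for $z_0$ a class which maps to the class of a point. Given $z_{k-1}$,
equation \eqref{eq:tau} shows that $q^!q_*z_{k-1}=0$ at level $c+2kR$. So
$q_*z_{k-1}=\delta z_k$ for some $z_k$ at this level, and
\[
\langle e_1\cdots e_k,z_k\rangle
=\langle e_1\cdots e_{k-1},q_*z_{k-1}\rangle
=\langle e_1\cdots e_{k-1},z_{k-1}\rangle=1 .
\]
The image of $z_n$ has nonzero top degree component, so it generates
$H_*(T)$. Therefore
\[
\ell_+(\varphi)\le\ell_-^0(\varphi)+2nR .
\]
The same inequality holds for $\varphi^{-1}$. By (S.\ref{S3}) we have
$\ell^0_-(\varphi^{-1})=-\ell_+^0(\varphi)\le-\ell_-^0(\varphi)$. Adding the
two inequalities gives \eqref{eq:bound}.

\step{3}{Proof of {\rm (P.\ref{Pi})} and {\rm (P.\ref{Pii})}}
Monotonicity and the two bounds in (P.\ref{Pi}) follow from (S.\ref{S2}). By
(S.\ref{S3}), conjugating $\varphi_H^t$ by $\chi\in\Ham(M)$ changes $\ell_+$
by at most $\ell_+(\chi)+\ell_+(\chi^{-1})$. This does not depend on $t$,
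which proves invariance.

Clearly $\zeta_b(aH)=a\,\zeta_b(H)$ for $a\ge0$. If $\{H,G\}=0$, then
$\varphi^t_{H+G}=\varphi_H^t\varphi_G^t$, and (S.\ref{S3}) gives
\begin{equation}\label{eq:sub}
\zeta_b(H+G)\le\zeta_b(H)+\zeta_b(G).
\end{equation}
In particular $\zeta_b(H)+\zeta_b(-H)\ge0$. All the tori $\varphi_H^t(T)$
lie in the compact set $T\cup\supp H$, so \eqref{eq:bound} gives the
opposite inequality. Thus $\zeta_b(-H)=-\zeta_b(H)$. Applying
\eqref{eq:sub} to $-H$ and $-G$, we see that \eqref{eq:sub} is an equality.

\step{4}{Proof of {\rm (P.\ref{Piii})}}
We use Fukaya's device \cite{Fu10} of transporting holomorphic curves by a
diffeomorphism which is only approximately symplectic. Let $K_1\subset B$ be
a compact neighborhood of $K$. Multiply $Y$ by a fixed compactly supported
function on $B$ which equals $1$ near $K_1$, and let $\rho$ be the time $t$
map of the resulting vector field on $M$. The fields \eqref{eq:elem} with
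$b\in K$ form a compact family. So there is $\epsilon>0$, depending only on
$K$ and these choices, such that for $|t|<\epsilon$:
\begin{itemize}
\item $\rho=Y_t$ on $\T^n\times K_1$;
\item $\rho_*J$ is $\omega$-tame for every $J$ in a fixed $C^0$ neighborhood
of $J_0$.
\end{itemize}
Put $b':=Y_t(b)$. Over $K_1$ we have
$\rho^*\lambda_{b'}=e^{\kappa t}\lambda_b$, where $\kappa=0$ for the first
field in \eqref{eq:elem} and $\kappa=1$ for the second.

Let $\varphi$ be generated by a Hamiltonian $G$ supported over the interior
of $K_1$, with $\varphi(T_b)$ transverse to $T_b$. Then
$\varphi':=\rho\varphi\rho^{-1}$ is generated by
$e^{\kappa t}G\circ\rho^{-1}$. For regular $J$ near $J_0$, the map $\rho$
identifies generators and strips, and hence gives an isomorphism
\[
\CF\big(T_b,\varphi(T_b);J\big)\cong
\CF\big(T_{b'},\varphi'(T_{b'});\rho_*J\big).
\]
Both Lagrangians lie over $K_1$, so this isomorphism multiplies actions by
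$e^{\kappa t}$. By (F.\ref{F1}), the invariant $\ell_+(\varphi')$ at $b'$ is
$e^{\kappa t}$ times the invariant $\ell_+(\varphi)$ at $b$. By
(S.\ref{S2}), this remains true without the transversality assumption. Apply
it to $\varphi=\varphi_H^\sigma$, divide by $\sigma$, and let
$\sigma\to\infty$. The factor $e^{\kappa t}$ cancels, and we obtain
(P.\ref{Piii}). \qed

\section{Proof of Theorem~\ref{C}}

We write $M=X(B)$ and $\pi\colon M\to B$ for the projection. We identify
${\rm T}_uB'$ with $H^1(L_u;\R)$ as in Section~\ref{sec:aa}.

\step{1}{A measure on $B'$}
The functions $h\circ\pi'$, $h\in C_c^\infty(B')$, have compact support and
Poisson commute. By (P.\ref{Pi}) and (P.\ref{Pii}), the map
$h\mapsto\zeta_b(h\circ\pi')$ is a positive linear functional, so it is
given by a measure $\mu_b$ on $B'$. The bounds in (P.\ref{Pi}) show that
$\mu_b$ is a probability measure and that
\begin{equation}\label{eq:supp}
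\supp\mu_b\subset\pi'(T_b).
\end{equation}
We must show that $\mu_b$ is a point mass.

\step{2}{Covariance of the measures}
Let $Y$ be an elementary field and $\eta:=\omega(Y,\cdot)$. Thus
$\eta=s\cdot\dd\theta$ or $\eta=\lambda_b$, and $\dd\eta=\kappa\omega$ with
$\kappa\in\{0,1\}$. The restriction of $\eta$ to each $L_u$ is closed, so
\[
Y'(u):=[\eta|_{L_u}]\in H^1(L_u;\R)={\rm T}_uB'
\]
defines a vector field on $B'$. We claim that for each $b$ there is
$\epsilon>0$ such that, for all the fields \eqref{eq:elem},
\begin{equation}\label{eq:cov}
\mu_{Y_t(b)}=(Y'_t)_*\mu_b\qquad\text{for }|t|<\epsilon .
\end{equation}

Let $G$ be the smooth function on $M$ which has mean zero on every $L_u$,
and for which $(\eta-\dd G)|_{L_u}$ is translation invariant. The field
$\widehat Y:=Y+\mathcal X_G$ is $\omega$-dual to $\eta-\dd G$. In
action-angle coordinates for $\pi'$ one sees that it projects to $Y'$. Both
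$Y_t$ and $\widehat Y_t$ multiply $\omega$ by $e^{\kappa t}$. The isotopy
$\widehat Y_t\circ Y_{-t}$ is defined near any given compact set for small
$t$, and it is generated by $(\widehat Y_t)_*\mathcal X_G$, which is
Hamiltonian. After cutting off its Hamiltonian, it agrees on that compact
set with an element of $\Ham(M)$.

Fix a compact neighborhood $K'$ of $\pi'(T_b)$, and let $H=h\circ\pi'$ with
$\supp h\subset K'$. For small $t$, the preceding paragraph shows that
$H\circ Y_{-t}$ is carried by an element of $\Ham(M)$ to
$H\circ\widehat Y_{-t}=(h\circ Y'_{-t})\circ\pi'$. By (P.\ref{Pi}) and
(P.\ref{Piii}),
\[
\int h\circ Y'_{-t}\,\dd\mu_{Y_t(b)}=\int h\,\dd\mu_b .
\]
The bound on $t$ depends only on $K'$ and $b$, because the fields
\eqref{eq:elem} form a compact family. Since both measures have mass one and
$\mu_b$ is supported in the interior of $K'$, this proves \eqref{eq:cov}.

\step{3}{A developing map for $B'$}
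For $s\in\R^n$ let $V_s(u):=[s\cdot\dd\theta|_{L_u}]$. As $s\cdot\dd\theta$
is closed, $V_s$ is a parallel vector field on $B'$. Suppose that it
vanishes somewhere, hence everywhere, for a unit vector $s$. Let $b_t$ be a
maximal integral curve of $\sum s_i\partial_{p_i}$ in $B$. By
\eqref{eq:cov}, the measure $\mu_{b_t}$ does not depend on $t$. Choose $u$
in its support. By \eqref{eq:supp}, $b_t$ stays in the compact set
$\pi(L_u)$, so it is defined for all $t\in\R$. This is absurd, because
$p(b_t)=p(b_0)+ts$ is unbounded.

Hence $\theta^*\colon H^1(\T^n;\R)\to H^1(L_u;\R)$ is an isomorphism for
every $u$. Define $p'\colon B'\to\R^n$ by
\begin{equation}\label{eq:pprime}
\oint_\gamma p\cdot\dd\theta=\langle p'(u),\theta_*\gamma\rangle
\qquad\text{for all }\gamma\in H_1(L_u;\Z).
\end{equation}
The periods on the left are action variables for $\pi'$. So $p'$ is a local
diffeomorphism, and $\dd p'(V_s)=s$. The class of $\lambda_b$ on $L_u$ is
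$V_{p'(u)-p(b)}(u)$. In particular, $\lambda_b$ is exact on $L_u$ if and
only if $p'(u)=p(b)$.

\step{4}{The support of $\mu_b$ is finite}
Apply \eqref{eq:cov} to the second field in \eqref{eq:elem}, which fixes
$b$. We find that the compact set $\supp\mu_b$ is invariant under $Y'_t$ for
small $t$. By Step 3,
\[
p'\circ Y'_t-p(b)=e^t\,\big(p'-p(b)\big).
\]
So the maximum of $|p'-p(b)|$ on $\supp\mu_b$ is zero. Thus $\supp\mu_b$ is
a compact subset of the discrete set $p'^{-1}(p(b))$.

\step{5}{$\mu_b$ is a point mass}
Let $u\in\supp\mu_b$ have mass $w>0$, and suppose that $w<1$. Choose
action-angle coordinates $(q,\vartheta)$ for $\pi'$ near $L_u$, taking for
$q$ the periods of $\lambda_b$. Then $q(u)=0$ by Step 4. Let $r:=|q|$, and
choose $\delta>0$ so that the ball $\{r\le\delta\}$ lies in the chart and
contains no other point of $\supp\mu_b$. Over this ball
\[
\lambda_b=q\cdot\dd\vartheta+\dd S
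\]
for a function $S$. Let $C:=2\max|S|$.

Take smooth nonincreasing functions $F,F_0\colon[0,\infty)\to[0,1]$ such
that $F=1$ on $[0,\delta/2]$, $\supp F\subset[0,\delta)$, $F_0=1$ near $0$,
and $\supp F_0\subset[0,\delta/2)$. For $\sigma\in[0,1]$ let
$H_\sigma:=F(r)+\sigma F_0(r)$, extended by zero to $M$. Then
\begin{equation}\label{eq:w}
\zeta_b(H_\sigma)=(1+\sigma)\,w .
\end{equation}
The flow of $H_\sigma$ preserves $r$. An orbit of duration $t$ in
$\{r<\delta/2\}$ has action at least
\[
t\,\big(1+\sigma F_0(r)-\sigma rF_0'(r)\big)-C\ \ge\ t-C .
\]
All other orbits, and their actions, are independent of $\sigma$.

Since $w<1$, we have $\ell_+(\varphi^t_{H_0})<t-C$ for all large $t$. Fix
such a $t$. The function $\sigma\mapsto\ell_+(\varphi^t_{H_\sigma})$ is
continuous by (S.\ref{S2}). By (S.\ref{S1}), as long as it is less than
$t-C$ it takes values in a nowhere dense set which does not depend on
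$\sigma$. So it is constant. Letting $t\to\infty$, we get
$\zeta_b(H_1)=\zeta_b(H_0)$, which contradicts \eqref{eq:w}. Hence $w=1$.

We define $\Psi(b):=u$. This is the required map, and it is clearly unique.
By Step 4,
\begin{equation}\label{eq:commute}
p'\circ\Psi=p .
\end{equation}

\step{6}{Proof of {\rm (P.\ref{P1})} and {\rm (P.\ref{P2})}}
Suppose that $\chi\in\Ham(M)$ displaces $L_{\Psi(b)}$ from $T_b$. Choose $h$
with $h(\Psi(b))=1$ and with support so small that
$h\circ\pi'\circ\chi^{-1}$ vanishes on $T_b$. Then (P.\ref{Pi}) gives
$\zeta_b(h\circ\pi')=0$, a contradiction. This proves (P.\ref{P1}).

By Step 3 and \eqref{eq:commute}, $\lambda_b$ is exact on $L:=L_{\Psi(b)}$,
and $\theta_*$ maps $H_1(L;\Z)$ injectively onto a subgroup
$\Lambda\subset\Z^n$ of finite index. We show that $\Lambda=\Z^n$ by the
covering argument of Lalonde and Sikorav \cite{LS91}. Otherwise the preimage
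of $L$ in $(\R^n/\Lambda)\times B$ has several components, which are
permuted transitively by translations of the torus. On a compact set, such a
translation agrees with a compactly supported Hamiltonian diffeomorphism. So
a closed exact Lagrangian would be displaceable, in contradiction with
(F.\ref{F1})--(F.\ref{F3}). Since $B'$ is connected, the conclusion holds
for all fibers $L_u$. This proves (P.\ref{P2}).

\step{7}{Proof of {\rm (P.\ref{P3})} and {\rm (P.\ref{P4})}}
By (P.\ref{P2}) and \eqref{eq:pprime}, the map $p'$ is an integral affine
chart near each point of $B'$. Apply \eqref{eq:cov} to the first fields in
\eqref{eq:elem}. It shows that, near $b$, the map $\Psi$ is the composition
of $p$ with the local inverse of $p'$ at $\Psi(b)$. So $\Psi$ is a local
isomorphism of integral affine manifolds.

If $K'\subset B'$ is compact, then \eqref{eq:supp} gives
$\Psi^{-1}(K')\subset\pi(\pi'^{-1}(K'))$. Hence $\Psi$ is proper. A proper
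local diffeomorphism between connected manifolds is a finite covering, which
proves (P.\ref{P3}).

If $p$ is injective, so is $\Psi$, by \eqref{eq:commute}. If $B$ is simply
connected, then $\pi_1(L_u)\to\pi_1(M)=\Z^n$ is onto by (P.\ref{P2}). So
$B'$ is simply connected, and the covering $\Psi$ is trivial. \qed

\section{Proof of Theorems~\ref{A} and \ref{D}, and two examples}
\label{sec:AD}

\begin{proof}[Proof of Theorem~\ref{A}]
Under (H.\ref{Hii}) the statement is contained in Theorem~\ref{C}. Assume
(H.\ref{Hi}), and let $\Gamma:=\pi_1(B)$.

\step{1}{Lifting both fibrations}
The pullback $\widetilde M$ of $M$ to $\widetilde B$ is a covering of $M$
with group $\Gamma$. It is isomorphic to $X(\widetilde B)$, because $\pi$ is
split. By (H.\ref{Hi}), this covering is trivial over $\pi'^{-1}(W)$ for
every small ball $W\subset B'$. So the components of the preimages of the
fibers of $\pi'$ are the fibers of a Lagrangian fibration
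$\widetilde M\to\widehat B'$. Here $\widehat B'$ is a connected covering of
$B'$ on which $\Gamma$ acts, with quotient $B'$.

Choose $J_0$ on $M$ as in Lemma~\ref{lem:confine}, and pull it back to
$\widetilde M$. Theorem~\ref{C} gives an isomorphism of integral affine
manifolds $\widetilde\Psi\colon\widetilde B\to\widehat B'$.

\step{2}{Equivariance}
An element $\gamma\in\Gamma$ acts on $\widetilde M$ by a symplectomorphism
which preserves $J_0$ and both fibrations. The form
$\gamma^*\lambda_{\gamma b}-\lambda_b$ is closed and vanishes on $T_b$. As
$\widetilde B$ is simply connected, it is the differential of a function
which is constant on $T_b$. So $\gamma$ identifies the filtered Floer
complexes at $b$ and at $\gamma b$, and
\[
\zeta_{\gamma b}(H\circ\gamma^{-1})=\zeta_b(H).
\]
The formula which defines $\widetilde\Psi$ now gives
$\widetilde\Psi(\gamma b)=\gamma\widetilde\Psi(b)$. Hence $\widetilde\Psi$
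descends to an isomorphism $\Psi\colon B\to B'$. The intersection property
follows from (P.\ref{P1}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
An integral affine isomorphism with linear part $A$ lifts to a
symplectomorphism, which acts on $\T^n$ by the inverse transpose of $A$.
Conversely, given a symplectomorphism $X(B_1)\to X(B_2)$, let $\pi'$ be its
composition with the projection to $B_2$. Theorem~\ref{C} gives an
isomorphism $B_1\to B_2$, both when $B_1$ is simply connected and when it is
an open subset of $\R^n$. An isomorphism between connected open subsets of
$\R^n$ is the restriction of a single element of $\GL(n,\Z)\ltimes\R^n$.
This proves (E.\ref{E1}) and (E.\ref{E2}).

Let $\pi'$ be as in (E.\ref{E3}). The components of $p'\circ\pi'$ are global
action variables, and they make $\pi'$ a principal $\T^n$-bundle. By
(P.\ref{P2}), every integral class of degree one on a fiber extends to
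$X(B)$. So the Chern classes of this bundle vanish, and it has a section
$\sigma$. Since $\omega$ is exact, so is $\sigma^*\omega$. Translating
$\sigma$ along the fibers by a suitable $1$-form on $B'$ makes it
Lagrangian. Hence $\pi'$ is isomorphic to the projection $X(B')\to B'$. The
isomorphism $\Psi$ identifies this projection with $X(B)\to B$.
\end{proof}

The first example shows that Theorem~\ref{A} needs a hypothesis such as
(H.\ref{Hi}).

\begin{example}\label{ex:torus}
Let $M=\R^4/\Z^4$ with $\omega=\dd x_1\wedge\dd y_1+4\,\dd x_2\wedge\dd y_2$.
The subtori tangent to $\partial_{y_1}$ and $\partial_{y_2}$ form a split
Lagrangian fibration with base $\R^2/(\Z\times4\Z)$. The vectors
$2\partial_{x_1}+\partial_{x_2}$ and $-2\partial_{y_1}+\partial_{y_2}$ span
another primitive isotropic sublattice. The corresponding action variables
are, up to sign, $2y_1+4y_2$ and $2x_1-4x_2$, so the base of this second
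fibration is $\R^2/(2\Z)^2$. The two bases are not isomorphic, because
$\GL(2,\Z)$ preserves the lattice $(2\Z)^2$.
\end{example}

The second example shows that $X(B)$ remembers how the sheets of $B$ are
connected, and not only how many there are.

\begin{example}
Milnor found a generically immersed circle in $\R^2$ which bounds two
immersed closed discs that do not differ by a reparametrization; see
\cite{Po68}. After a small diffeomorphism of the plane, no nontrivial
integral affine map preserves the curve. Let $B_1$ and $B_2$ be the two open
discs, regarded as spread domains. Away from the curve, each immersion
covers a point as many times as the curve winds around it. So $X(B_1)$ and
$X(B_2)$ are diffeomorphic, they coincide outside compact sets, and their
torus actions have the same Duistermaat--Heckman measure.

They are not symplectomorphic. Otherwise (E.\ref{E2}) would give an
isomorphism $B_1\to B_2$ covering an integral affine map of the plane. That
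map preserves the number of sheets, hence the curve, so it is the identity.
The isomorphism is then an isometry for the pulled back Euclidean metrics.
It extends to the metric completions, and gives a reparametrization between
the two closed discs.
\end{example}

\begin{remark}
Our method does not cover fibrations which are not split. For these,
$\omega$ need not be exact over $\widetilde B$, and the fibers may bound
discs of nonzero area. We do not know whether Theorem~\ref{A} holds for
them.
\end{remark}

\section{Appendix}

\subsection{Action-angle variables}\label{sec:aa}
We recall some facts from \cite{Du80}. Let $\pi\colon M\to B$ be a
Lagrangian fibration with fibers $L_u$. Near each fiber there are
coordinates $(q,\vartheta)\in\R^n\times\T^n$ in which
$\omega=\sum\dd q_i\wedge\dd\vartheta_i$ and $\pi$ is the projection to $q$.
The charts $q$ define the integral affine structure of $B$.

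If $v\in{\rm T}_uB$ and $\widetilde v$ is a lift of $v$ along $L_u$, then
$v\mapsto[\omega(\widetilde v,\cdot)|_{L_u}]$ is an isomorphism
${\rm T}_uB\to H^1(L_u;\R)$. It sends $\partial_{q_i}$ to
$[\dd\vartheta_i]$. If $\omega=\dd\lambda$, one may take for $q$ the periods
of $\lambda$ over a basis of $H_1(L_u;\Z)$.

The bundle ${\rm T}^*B$ acts on $M$ by translations along the fibers, and
the stabilizers form the lattice bundle spanned by the $\dd q_i$.
Translating a section $\sigma$ by a $1$-form $\beta$ changes
$\sigma^*\omega$ by $\pm\dd\beta$. A Lagrangian section identifies $M$ with
the quotient of ${\rm T}^*B$ by the lattice bundle. If the affine structure
comes from a map $p\colon B\to\R^n$, this quotient is $X(B)$.

\subsection{Proof of Lemma~\ref{lem:confine}}\label{sec:confine}
Choose a Riemannian metric $g$ on $B$. Choose also a Lagrangian complement
to the vertical bundle which is invariant under translations of the angles.
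This identifies ${\rm T}M$ with $\pi^*({\rm T}B\oplus{\rm T}^*B)$. For a
positive function $\epsilon$ on $B$, let $J_\epsilon$ be the compatible
structure whose metric is $\epsilon^{-1}g\oplus\epsilon g^{-1}$. It is
invariant under translations of the angles.

If $B$ is compact, any $\epsilon$ will do. Otherwise, let
$f\colon B\to[0,\infty)$ be smooth and proper, and consider the compact
shells $A_k:=f^{-1}([2k,2k+1])$.

Fix $k$, and suppose that $\epsilon$ is constant on $A_k$. Cover $A_k$ by
finitely many action charts. On the universal cover of $M$, the angles
$\vartheta$ over such a chart are real valued, and we may use the Darboux
coordinates
\[
Q:=\epsilon^{-1/2}q,\qquad\Theta:=\epsilon^{1/2}\vartheta .
\]
In these coordinates $J_\epsilon$ does not depend on $\Theta$. On each unit
ball it is $O(\epsilon^{1/2})$-close, with its derivatives, to a constant
compatible structure, and these constant structures range over a compact
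set. By the monotonicity lemma \cite{Si94}, there is $c>0$, independent of
small $\epsilon$, such that a nonconstant $J_\epsilon$-curve which is proper
in one of these balls and passes through its center has area at least $c$.

Let $v$ be a map as in the definition of a confining structure, with
$\pi(K)\subset\{f<2k\}$. Suppose that $f\circ\pi\circ v$ reaches the value
$2k+1$. Since its domain is a disc, $v$ lifts to the universal cover of $M$.
The function $f$ varies by $O(\epsilon^{1/2})$ on each unit ball. So the
lift passes through the centers of at least $c'\epsilon^{-1/2}$ disjoint
unit balls lying over $A_k$, where $c'>0$ does not depend on $\epsilon$, and
it is proper in each of them. Its area over $A_k$ is therefore at least
$cc'\epsilon^{-1/2}$. This exceeds $k$ if $\epsilon$ is a small enough
constant $\epsilon_k$.

Let $J_0:=J_\epsilon$, where $\epsilon$ is a positive function equal to
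$\epsilon_k$ on each $A_k$. A map of area at most $E$ cannot cross a shell
$A_k$ with $k>E$ and $2k>\max_Kf\circ\pi$. So $J_0$ is confining.

Finally, let $v$ be a map of the same kind into a covering space of $M$. Its
projection stays in a compact subset of $M$ which depends only on $K$ and
$E$. Over this subset the covering space has uniformly bounded geometry. The
monotonicity lemma then bounds the distance from the image of $v$ to $K$ in
terms of $E$. Hence the pullback of $J_0$ is confining. \qed

\end{document}
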